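\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\E}{\mathsf{E}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Df}{\mathsf{D}}
\newcommand{\Sf}{\mathsf{S}}
\newcommand{\Tf}{\mathsf{T}}
\newcommand{\Uf}{\mathsf{U}}
\newcommand{\Rf}{\mathsf{R}}
\newcommand{\Bf}{\mathsf{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
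\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[From Quantized Vortex Lines to the HVBK Equation]{From Quantized Vortex Lines to the Hall--Vinen--Bekarevich--Khalatnikov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the zero-temperature \emph{Hall--Vinen--Bekarevich--Khalatnikov (HVBK) equation}, the standard macroscopic model of a superfluid filled with quantized vortex lines, from the Gross--Pitaevskii equation on $\R^3$. The number of lines is of order $|\log\vep|$, where $\vep$ is the core size. This scaling is \emph{critical}: the self-energy of the lines is comparable to their interaction energy, and it survives in the limit as a tension force added to the Euler equation. For arbitrary smooth data of bounded energy and for all times, we show that every limit of the currents solves the HVBK equation up to a Reynolds stress bounded by the loss of energy. If the data are well prepared and the HVBK equation has a smooth solution, we prove quantitative convergence to that solution for as long as it exists. No symmetry is assumed, and nothing is assumed about the vortex set at positive times. The proof uses a \emph{modulated energy with a corrector}, following Rosenzweig's derivation of the Euler equation from a Coulomb Bose gas. The main new tool is a commutator estimate for vortex lines, obtained by writing both the energy and the stress as integrals of squared circulations over a family of ellipses.
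\end{abstract}
\maketitle

\section{Introduction}
The zero-temperature \emph{Hall--Vinen--Bekarevich--Khalatnikov (HVBK) equation}
\begin{equation}\label{eq:HVBK}
\begin{cases}
\p_t v+v\cdot\nabla v+\nabla p=\la\,\om\cdot\nabla\dfrac{\om}{|\om|}\\
\dv v=0,\qquad \om=\curl v,
\end{cases}
\qquad (t,x)\in\R\times\R^3,
\end{equation}
governs the averaged velocity $v$ of a superfluid threaded by many quantized vortex lines \cite{HV,Hall,BK}. The constant $\la>0$ is the tension of the lines. Equation \eqref{eq:HVBK} says that each line moves with the velocity $v$ induced by all the lines, plus $\la$ times its own binormal curvature. It is a Hamiltonian system \cite{Holm} with energy
\begin{equation}\label{eq:H}
\Hc(v)\coloneqq\frac12\int_{\R^3}|v|^2dx+\la|\om|(\R^3).
\end{equation}
The equation has been used since around 1960 to describe rotating helium and bundles of vortices \cite{Donnelly}, on the basis of phenomenological arguments. In this article we derive it from the Schr\"odinger dynamics of the condensate wave function.

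\subsection{Background}
The usual model in which quantized vortices appear is the \emph{Gross--Pitaevskii equation}
\begin{equation}\label{eq:GP}
i\hbar\p_t\psi=-\frac{\hbar^2}{2}\Delta\psi+\frac{\hbar^2}{2\vep^2}(|\psi|^2-1)\psi .
\end{equation}
A vortex has a core of size $\vep$ and circulation $2\pi\hbar$. A flow with velocity of order one therefore contains about $\hbar^{-1}$ vortices, and their total self-energy is of order $\hbar|\log\vep|$.

In two dimensions, finitely many vortices follow the point vortex system as $\vep\to0$ \cite{CJ,LX}. Jerrard and Spirn \cite{JSp} obtained the Euler equation when the number of vortices grows very slowly. Serfaty \cite{Ser17} obtained it for $|\log\vep|\ll\hbar^{-1}\ll\vep^{-1}$ by a modulated energy argument. In her regime the self-energy is negligible.

In three dimensions, the self-energy is proportional to the length of the lines, and so it affects their motion. For a bounded number of lines, the expected law is the binormal curvature flow. Jerrard \cite{Jer} proved a conditional result in this direction and treated the circle. Jerrard and Smets developed a weak formulation of the flow with a weak-strong stability principle \cite{JS15}, and treated coaxial rings \cite{JS18} and nearly parallel filaments \cite{JS21}. For recent work on the filament conjecture for \eqref{eq:GP}, see del Pino, Juneman, Musso, and Wei \cite{dPJMW}. Mean-field limits of filament models with a mollified Biot--Savart law, leading to the Euler equation, were studied in \cite{BCF}.

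For a diverging number of lines, the closest result is static. Building on \cite{JSo,ABO}, Baldo, Jerrard, Orlandi, and Soner \cite{BJOS} proved that when $\hbar^{-1}$ is of order $|\log\vep|$, the energy of \eqref{eq:GP} $\Gamma$-converges to \eqref{eq:H}. To our knowledge, the corresponding dynamical limit has not been established, and \eqref{eq:HVBK} has not been rigorously derived from \eqref{eq:GP} in any regime.

\subsection{Informal statement of results}
Fix $\la>0$ and set, throughout the article,
\begin{equation}\label{eq:scale}
L\coloneqq\log\frac1\vep,\qquad \hbar\coloneqq\frac{2\la}{L},\qquad \kappa\coloneqq2\pi\hbar,\qquad \delta_\vep\coloneqq\frac{\log L}{L}.
\end{equation}
Thus $\la=\frac{\kappa}{4\pi}\log\frac1\vep$, which to leading order is the value of the tension used in the physics literature. We study the current $j=\hbar\operatorname{Im}(\bar\psi\nabla\psi)$ of solutions to \eqref{eq:GP} whose energy stays bounded as $\vep\to0$.

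Our first result (Theorem \ref{thm:main}) is a stability estimate around a smooth solution $v$ of \eqref{eq:HVBK}. If the current converges to $v^0$ at time zero and the energy converges to $\Hc(v^0)$, then $j^t$ converges to $v^t$ for as long as $v$ remains smooth. The squared error is at most a constant times its initial size, measured by the modulated energy, plus $O(\delta_\vep)$. We construct such initial data in Proposition \ref{prop:data}.

Our second result (Theorem \ref{thm:diss}) needs neither a smooth solution nor prepared data, and it is global in time. Every limit of the currents satisfies the weak form of \eqref{eq:HVBK} up to an error bounded \emph{linearly} by the energy lost in the limit. If no energy is lost, the limit is a weak solution.

We treat only zero temperature, so there is no normal fluid and no mutual friction. We also do not develop a general Cauchy theory for smooth solutions of \eqref{eq:HVBK}; see Remark \ref{rem:axi} for a class of global ones.

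\subsection{Comments on the proof}
We follow the scheme by which Rosenzweig \cite{Ros} derived the Euler equation from a Bose gas with supercritical Coulomb coupling, which in turn builds on \cite{Bre,Ser17,Ser20,GP,HkI}. One differentiates a modulated energy, cancels the dangerous terms by a corrector, and closes a Gronwall inequality with a commutator estimate for a renormalized energy. In \cite{Ros}, the scaling is chosen so that the error made in the renormalization vanishes. Here the self-energy is of order one, and it is the source of the tension. We subtract it by means of a vector field $\xi$ with $|\xi|\le1$, which points along the limiting vortex lines. Our \emph{modulated energy} is
\begin{equation}\label{eq:G}
\G(\psi;v,\xi)\coloneqq\E(\psi)-\int_{\R^3}(v+\la\curl\xi)\cdot j\,dx+\frac12\int_{\R^3}|v|^2dx,
\end{equation}
where $\E$ is the energy of \eqref{eq:GP}. The terms containing $v$ are those of \cite{Ser17}. The use of $\xi$ as a calibration of length comes from Jerrard and Smets \cite{JS15}.

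The time derivative of $\G$ contains the difference $\Sf$ between the quantum stress and a linearization of the HVBK stress. We need $|\Sf|\lesssim\G+o(1)$. No such bound can hold at a fixed time: adding a gradient of size $\sigma$ to the velocity field of a vortex changes the energy by $\sigma^2$, but may change the stress by $\sigma$. We therefore treat the divergence-free and gradient parts of the velocity separately.

For the divergence-free part, we write the kinetic energy as $\int\Gamma^2d\nu$, where $\Gamma$ is the circulation around an ellipse and $\nu$ is a measure on ellipses. This is an analogue for vector fields of the Fefferman--de la Llave formula \cite{FdL}. Integrals of squared linking numbers, and the inequality $m^2\ge|m|$ for integers, appear in the work of Banchoff and Pohl \cite{BP}. Since $\Gamma$ is nearly an integer multiple of $\kappa$, the renormalized energy becomes the integral of an essentially \emph{nonnegative} function $\Gamma^2-\kappa s\Gamma$, with $|s|\le1$. The key point is that the stress is given by the same integral with a \emph{bounded weight}. The commutator estimate for this part is then immediate. We never locate the vortices, and we need no ball construction.

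The cross term between the two parts describes the interaction of vortices with sound. Sound oscillates much faster than circulations change, as in the incompressible limit \cite{LM}. We use this to build a small corrector $\K$ whose time derivative cancels the cross term. In three dimensions the energy alone does not control the natural bilinear corrector, and both of its factors have to be truncated. Quantization shows that truncating the circulation costs only $O(\G)$.

\subsection{Organization of article}
Section \ref{sec:pres} fixes the notation and states the results. Section \ref{sec:proof} contains the proofs. We differentiate the modulated energy in Section \ref{ssec:td}, prove the static inequalities in Section \ref{ssec:fi}, and construct the corrector in Section \ref{ssec:cor}. Theorems \ref{thm:main} and \ref{thm:diss} are proved in Sections \ref{ssec:gron} and \ref{ssec:diss}. Section \ref{ssec:ex} treats vortex bundles and initial data.

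\section{Presentation of results}\label{sec:pres}

\subsection{Basic notation}
Function spaces are on $\R^3$, and $H^\infty=\bigcap_kH^k$. We write $\|\cdot\|_p$ for the $L^p$ norm and $\ip{\cdot}{\cdot}$ for the real $L^2$ pairing. Superscripts denote time. We let $Q=\nabla\Delta^{-1}\dv$ be the projection onto gradients and $P=I-Q$. Matrices carry the Frobenius norm. We fix a radial probability density $\eta\in C_c^\infty$ and put $\eta_h=h^{-3}\eta(\cdot/h)$. An oriented curve $\gamma$ is identified with the vector measure $[\gamma]:\phi\mapsto\int_\gamma\phi\cdot dl$, and $|\gamma|$ is its length. For a finite vector measure $\om$, we write $\om=\hat\om|\om|$ with $|\hat\om|=1$.

The symbol $C_0$ denotes absolute constants. The symbols $C$ and $O(\cdot)$ involve constants that may depend on $\la$, on the energy bound $\E_*$, and on the smooth fields under consideration, but never on $\vep$ or $\psi$. We always assume that $\vep$ is small.

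\subsection{Quantum setup}
For $\psi^0\in1+H^\infty$, equation \eqref{eq:GP} has a unique global solution with $\psi-1\in C^\infty(\R;H^\infty)$; see \cite{BS,Ger}. By a \emph{solution} we always mean such a function. Set
\[
\rho\coloneqq|\psi|^2,\quad j\coloneqq\hbar\operatorname{Im}(\bar\psi\nabla\psi),\quad \Tf\coloneqq\hbar^2\operatorname{Re}(\nabla\psi\otimes\nabla\bar\psi),\quad e_\vep\coloneqq\frac{\hbar^2}{2}|\nabla\psi|^2+\frac{\hbar^2}{4\vep^2}(\rho-1)^2 .
\]
The energy $\E(\psi)\coloneqq\int e_\vep\,dx$ is conserved, and
\begin{equation}\label{eq:cons}
\p_t\rho+\dv j=0,\qquad \p_tj+\dv\Tf+\nabla\Big(\frac{\hbar^2}{4\vep^2}(\rho^2-1)-\frac{\hbar^2}{4}\Delta\rho\Big)=0 .
\end{equation}
Let $J\coloneqq j/|\psi|$, with $J=0$ where $\psi=0$. Almost everywhere,
\begin{equation}\label{eq:TJ}
\Tf=J\otimes J+\hbar^2\nabla|\psi|\otimes\nabla|\psi|.
\end{equation}
Hence $2\E=\|J\|_2^2+\Uf$, where
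\[
\Uf\coloneqq\int\Big(\hbar^2\big|\nabla|\psi|\big|^2+\frac{\hbar^2}{2\vep^2}(\rho-1)^2\Big)dx .
\]
Since $|j-J|\le|\rho-1||J|$, we have
\begin{equation}\label{eq:apriori}
\|J\|_2^2\le2\E,\qquad\|\Tf\|_1\le2\E,\qquad\|\rho-1\|_2\le C\vep L\,\E^{1/2},\qquad\|j-J\|_1\le C\vep L\,\E .
\end{equation}

\subsection{Main theorems}
The direction $\hat\om$ is undefined where the vorticity vanishes, so we have to say what a smooth solution of \eqref{eq:HVBK} is. We call $(v,\xi)$ \emph{admissible} if $v\in H^\infty$ is divergence-free and $\xi\in C_c^\infty(\R^3;\R^3)$ satisfies $|\xi|\le1$.

\begin{defn}\label{def:cal}
A \emph{calibrated solution} on $[0,T]$ is a family of admissible pairs $(v^t,\xi^t)$ such that $\om=\curl v$ and $\xi$ belong to $C_c^\infty([0,T]\times\R^3)$, $\xi\cdot\om=|\om|$, and the following holds. With
\[
X\coloneqq v+\la\curl\xi,\qquad A\coloneqq\tfrac12(\nabla X+\nabla X^{T}),\qquad
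\Rf\coloneqq\p_t\xi+X\cdot\nabla\xi-\xi\cdot\nabla X+(A\xi\cdot\xi)\xi,
\]
there is a constant $C$ such that
\begin{equation}\label{eq:cal}
\p_tv=P(X\times\om),\qquad |\Rf|^2+|\Rf\cdot\xi|\le C(1-|\xi|^2).
\end{equation}
\end{defn}

Where $\om\ne0$ we have $\xi=\hat\om$ and $\curl\xi\times\om=\om\cdot\nabla\hat\om$. So the first condition in \eqref{eq:cal} is \eqref{eq:HVBK}, and it implies $\Rf=0$ there. The second condition only concerns the extension of $\hat\om$ to the rest of space. Proposition \ref{prop:bundle} below shows that a suitable extension exists for every smooth bundle of closed vortex lines.

\begin{thm}\label{thm:main}
Let $\la,\E_*>0$, and let $(v,\xi)$ be a calibrated solution on $[0,T]$. There are $C,\vep_0>0$ such that for $\vep<\vep_0$, every solution $\psi$ of \eqref{eq:GP}, \eqref{eq:scale} with $\E(\psi)\le\E_*$ satisfies
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\Big(\|j^t-v^t\|_{H^{-2}}^2+|\G(\psi^t;v^t,\xi^t)|\Big)\le C\Big(|\G(\psi^0;v^0,\xi^0)|+\frac{\log|\log\vep|}{|\log\vep|}\Big).
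\end{equation}
Consequently, if solutions $\psi_\vep$ satisfy
\begin{equation}\label{eq:wp}
j_\vep^0\to v^0\ \text{ in distributions},\qquad \E(\psi_\vep^0)\to\Hc(v^0)\qquad\text{as }\vep\to0,
\end{equation}
then $j_\vep^t\to v^t$ in $H^{-2}$, uniformly for $t\in[0,T]$.
\end{thm}

The next two propositions show that the hypotheses can be met.

\begin{prop}\label{prop:data}
Let $(v^0,\xi^0)$ be admissible, with $\om^0=\curl v^0$ and $\xi^0\cdot\om^0=|\om^0|$. Then there are $\psi_\vep^0\in1+H^\infty$ satisfying \eqref{eq:wp}.
\end{prop}

\begin{prop}\label{prop:bundle}
Let $\mathcal O\subset\R^2$ be bounded and open, and let $0\le\varpi\in C_c^\infty(\mathcal O)$. Let $\gamma^t:\overline{\mathcal O}\times\mathbb S^1\to\R^3$, $t\in[0,T]$, be a smooth family of embeddings. Let $v^t\in L^2$ be the divergence-free field with vorticity $\om^t=\int\varpi(a)[\gamma^t(a,\cdot)]\,da$. If
\[
\p_t\gamma=v(\gamma)+\la\frac{\p_s\gamma\times\p_s^2\gamma}{|\p_s\gamma|^3},
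\]
then there is a field $\xi$ such that $(v,\xi)$ is a calibrated solution.
\end{prop}

\begin{remark}\label{rem:axi}
The tubes in Proposition \ref{prop:bundle} may be knotted and linked. The simplest example is a bundle of coaxial rings. In cylindrical coordinates, $\om=r\zeta e_\theta$ with $0\le\zeta\in C_c^\infty(\{r>0\})$, and \eqref{eq:HVBK} becomes
\[
\p_t\zeta+\Big(v+\frac{\la}{r}e_z\Big)\cdot\nabla\zeta=0 .
\]
The extra drift is divergence-free, smooth for $r>0$, and does not change $r$. So the classical argument for axisymmetric Euler flows without swirl \cite[Section 4.3]{MB} gives global smooth solutions. For these, Theorem \ref{thm:main} applies with any $T$, and the wave functions need not be symmetric.
\end{remark}

\begin{remark}
The current does not converge strongly in $L^2$. Under \eqref{eq:wp}, the proof gives $\|J_\vep^t-v^t\|_2^2\to2\la|\om^t|(\R^3)$. This concentrated energy is what carries the tension.
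\end{remark}

Our second theorem concerns arbitrary data. The notion of solution it produces is in the spirit of the dissipative and measure-valued solutions of the Euler equation \cite{Lions,BDS}.

\begin{thm}\label{thm:diss}
Let $\la>0$, and let $\psi_\vep$ be solutions of \eqref{eq:GP}, \eqref{eq:scale} with $\E(\psi_\vep)\to\E_0<\infty$ along a sequence $\vep\to0$. Along a subsequence, $j_\vep\to v$ in distributions on $\R\times\R^3$, and $\curl j_\vep^t\to\om^t=\curl v^t$ in distributions for every $t$. The limit $v$ is divergence-free and weakly continuous in $L^2$. For every $t$, $\om^t$ is a finite measure and $\Hc(v^t)\le\E_0$.

Moreover, there is an absolute constant $C_0$ with the following property. For each divergence-free $\phi\in C_c^\infty$, the function $t\mapsto\ip{\phi}{v^t}$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{eq:diss}
\left|\frac{d}{dt}\ip{\phi}{v^t}-\int\nabla\phi:v^t\otimes v^t\,dx+\la\int\nabla\phi:\hat\om^t\otimes\hat\om^t\,d|\om^t|\right|\le C_0\|\nabla\phi\|_\infty\big(\E_0-\Hc(v^t)\big).
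\end{equation}
In particular, $v$ is a weak solution of \eqref{eq:HVBK} on any time interval on which $\Hc(v^t)=\E_0$.
\end{thm}

\begin{remark}
Suppose that \eqref{eq:wp} holds. By lower semicontinuity, as $t\to0$ we have $v^t\to v^0$ in $L^2$ and $|\om^t|(\R^3)\to|\om^0|(\R^3)$. By Reshetnyak's continuity theorem and \eqref{eq:diss}, the initial acceleration of every limit is then exactly the one given by \eqref{eq:HVBK}. Thus the tension force is detected for all the data of Proposition \ref{prop:data}, whether or not they launch a smooth solution.
\end{remark}

\section{Main proof}\label{sec:proof}
In Sections \ref{ssec:td}--\ref{ssec:diss}, $\psi$ is a solution with $\E(\psi)\le\E_*$. For a symmetric traceless matrix $A$ and $\xi\in\R^3$, put
\begin{equation}\label{eq:ell}
\ell(A,\xi)\coloneqq(A\xi\cdot\xi)\xi-2A\xi+\tfrac25(1-|\xi|^2)A\xi .
\end{equation}
If $|\xi|=1$, then $\om\mapsto\ell(A,\xi)\cdot\om$ is the linearization of $\om\mapsto-A\om\cdot\om/|\om|$ at $\xi$. For a field $A$ of such matrices and an admissible pair $(v,\xi)$, define the \emph{stress defect}
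\begin{equation}\label{eq:S}
\Sf(\psi;A,v,\xi)\coloneqq\int A:\Tf\,dx-2\ip{Av}{j}+\ip{Av}{v}-\la\ip{\curl\ell(A,\xi)}{j}.
\end{equation}

\subsection{Time derivative}\label{ssec:td}

\begin{prop}\label{prop:td}
Let $(v,\xi)$ be a calibrated solution, with $X,A,\Rf$ as in Definition \ref{def:cal}. Set
\[
\Bf\coloneqq X\cdot v-\Delta^{-1}\dv(X\times\om),\qquad Z\coloneqq\Rf+\tfrac25(1-|\xi|^2)A\xi .
\]
Then
\begin{equation}\label{eq:td}
\frac{d}{dt}\Big(\G(\psi;v,\xi)+\ip{\Bf}{\rho-1}\Big)=-\Sf(\psi;A,v,\xi)-\la\ip{\curl Z}{j}+\ip{\p_t\Bf}{\rho-1}.
\end{equation}
\end{prop}

\begin{proof}
Since $X\times\om$ is smooth and compactly supported, $v$ and $\Bf$ belong to $C^\infty([0,T];H^\infty)$. As $\dv X=0$, conservation of energy and \eqref{eq:cons} give
\begin{align*}
\frac{d}{dt}\G&=-\int A:\Tf\,dx-\ip{\p_tX}{j}+\ip{v}{\p_tv}\\
&=-\Sf-\ip{\p_tv+2Av}{j}-\la\ip{\curl(\p_t\xi+\ell(A,\xi))}{j}+\ip{v}{\p_tv+Av}.
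\end{align*}
The last term vanishes, because
\[
\ip{v}{Av}=-\ip{X}{v\cdot\nabla v}=-\ip{X}{\om\times v}=-\ip{v}{\p_tv}.
\]
Summing over repeated indices, we have $X\times\om=X_k\nabla v_k-X\cdot\nabla v$ and $2Av=v_k\nabla X_k+v\cdot\nabla X$. Hence
\[
\p_tv+2Av=\nabla\Bf+v\cdot\nabla X-X\cdot\nabla v=\nabla\Bf+\curl(X\times v)=\nabla\Bf-\la\curl(X\times\curl\xi).
\]
In the same way, $-X\times\curl\xi=X\cdot\nabla\xi+\xi_k\nabla X_k-\nabla(X\cdot\xi)$, so that
\[
\p_t\xi+\ell(A,\xi)-X\times\curl\xi=Z-\nabla(X\cdot\xi).
\]
Therefore $\frac{d}{dt}\G=-\Sf-\ip{\nabla\Bf}{j}-\la\ip{\curl Z}{j}$. Finally, $\ip{\nabla\Bf}{j}=\ip{\Bf}{\p_t\rho}$ by \eqref{eq:cons}.
\end{proof}

The term $\ip{\Bf}{\rho-1}$ plays the role of the pressure corrector in \cite{Ros}.

\subsection{Functional inequalities}\label{ssec:fi}
The estimates of this subsection hold at a fixed time. Their constants are uniform when $v,\xi,A$ range over bounded subsets of $H^4$ and $\supp\xi$ stays in a fixed ball. We use the three scales
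\begin{equation}\label{eq:radii}
r_0\coloneqq\vep L^4,\qquad r_-\coloneqq\vep L^6,\qquad r_+\coloneqq L^{-2}.
\end{equation}

Let $D\coloneqq\{y\in\R^2:y_1^2/3+3y_2^2\le1\}$, an ellipse of area $\pi$. For $x\in\R^3$, $r>0$, and $O\in SO(3)$ with columns $f_1,f_2,n$, let $\gamma_{x,r,O}$ be the boundary of $\{x+y_1f_1+y_2f_2:y\in rD\}$, oriented by $n$. For a vector field $W$, define
\[
\Gamma[W](x,r,O)\coloneqq\oint_{\gamma_{x,r,O}}W\cdot dl .
\]
For fixed $(r,O)$ this is a convolution with a finite measure, so it makes sense for $W\in L^p$. With $dO$ the Haar probability measure, set
\[
d\nu_\infty\coloneqq\frac{dx\,dr\,dO}{\pi^2r^3},\qquad \nu\coloneqq\mathbf 1_{\{r_-\le r\le r_+\}}\nu_\infty,\qquad\|\cdot\|_\nu\coloneqq\|\cdot\|_{L^2(\nu)} .
\]
Functions of $x$ that multiply $\Gamma$ are evaluated at the center of the ellipse. Minkowski's inequality and Stokes' theorem give, for fixed $(r,O)$,
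\begin{equation}\label{eq:fixed}
\|\Gamma[W]\|_{L^1_x}\le Cr\|W\|_1,\qquad\|\Gamma[W]\|_{L^2_x}\le\pi r^2\|\curl W\|_2,
\end{equation}
and also $\|\Gamma[\chi W]-\chi\Gamma[W]\|_{L^2_x}\le Cr^2\|\nabla\chi\|_\infty\|W\|_2$ for scalar $\chi$. Integrating in $r$, we obtain
\begin{equation}\label{eq:basic}
\begin{gathered}
\|\Gamma[W]\|_{L^1(\nu)}\le Cr_-^{-1}\|W\|_1,\qquad\|\Gamma[W]\|_\nu\le Cr_+\|\curl W\|_2,\\
\|\Gamma[\chi W]-\chi\Gamma[W]\|_\nu\le Cr_+\|\nabla\chi\|_\infty\|W\|_2 .
\end{gathered}
\end{equation}
For a symmetric traceless matrix $A$, define the weight
\[
w_A(O)\coloneqq Af_1\cdot f_1-Af_2\cdot f_2-2An\cdot n,\qquad|w_A|\le4|A| .
\]

\begin{lemma}\label{lem:rep}
Let $W\in L^2$, and let $A$ be a constant symmetric traceless matrix. Then
\begin{equation}\label{eq:rep}
\int\Gamma[W]^2d\nu_\infty=\|PW\|_2^2,\qquad\int w_A\Gamma[W]^2d\nu_\infty=\ip{PW}{APW}.
\end{equation}
In particular,
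\begin{equation}\label{eq:D}
\Df[W]\coloneqq\|W\|_2^2-\|\Gamma[W]\|_\nu^2=\|QW\|_2^2+\int\Gamma[W]^2d(\nu_\infty-\nu)\ge0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:sob}
\|\Gamma[W]\|_\nu\le Cr_-^{-1/2}\|W\|_{H^{-1/2}},\qquad\|W\|_{H^{-1}}^2\le C\Df[W]+r_+^2\|W\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(|\zeta|)=\int_{|y|\le1}e^{-i\zeta\cdot y}dy$ be the Fourier transform of the unit disc. Then $\int_0^\infty\Phi(s)^2s\,ds=2\pi^2$ by Plancherel's theorem, and $|\Phi(s)|\le Cs^{-3/2}$.

Fix a frequency $k\neq0$. For $n$ not parallel to $k$, let $e=n\times k/|n\times k|$, and let $g$ be the unit vector along the projection of $k$ onto $n^\perp$. Then $e=n\times g$. Write
\[
f_1=\cos\alpha\,g+\sin\alpha\,e,\qquad f_2=-\sin\alpha\,g+\cos\alpha\,e .
\]
Under $dO$, the vector $n$ is uniform on the sphere, and $\alpha$ is uniform and independent of $n$. By Stokes' theorem, the Fourier transform of $\Gamma[W]$ in $x$ satisfies
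\begin{equation}\label{eq:symbol}
|\widehat{\Gamma[W]}|^2=r^4\Phi(r\mu)^2|n\times k|^2|e\cdot\hat W|^2,\qquad\mu^2=|n\times k|^2\big(3\cos^2\alpha+\tfrac13\sin^2\alpha\big).
\end{equation}
Consequently,
\[
\int_0^\infty|\widehat{\Gamma[W]}|^2\frac{dr}{\pi^2r^3}=m(\alpha)|e\cdot\hat W|^2,\qquad m(\alpha)\coloneqq\frac{2}{3\cos^2\alpha+\frac13\sin^2\alpha}.
\]
The averages in $\alpha$ of $m$, $m\cos2\alpha$, and $m\sin2\alpha$ are $2$, $-1$, and $0$. Since
\[
w_A=\cos2\alpha\,(Ag\cdot g-Ae\cdot e)+2\sin2\alpha\,Ag\cdot e-2An\cdot n
\]
and $A$ is traceless, the average of $mw_A$ in $\alpha$ is
\[
Ae\cdot e-Ag\cdot g-4An\cdot n=2Ae\cdot e-3An\cdot n .
\]
Next write $n=\cos\vartheta\,k/|k|+\sin\vartheta\,e'$. Here $(e,e')$ is a uniformly rotated orthonormal basis of $k^\perp$, independent of $\vartheta$. The averages of $\cos^2\vartheta$ and $\sin\vartheta\cos\vartheta$ are $\frac13$ and $0$. Using tracelessness again, the average of $An\cdot n$ in $\vartheta$ is $\frac13(Ae'\cdot e'-Ae\cdot e)$. So the average of $mw_A$ in $\alpha$ and $\vartheta$ is $3Ae\cdot e-Ae'\cdot e'$.

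Finally, let $(b,b')$ be a fixed orthonormal basis of $k^\perp$. Averaging over $e$, we find that
\[
(e\cdot b)^2,\qquad(e\cdot b)^2Ae\cdot e,\qquad(e\cdot b)^2Ae'\cdot e'
\]
have respective means
\[
\tfrac12,\qquad\tfrac38Ab\cdot b+\tfrac18Ab'\cdot b',\qquad\tfrac18Ab\cdot b+\tfrac38Ab'\cdot b' .
\]
Thus $m(e\cdot b)^2$ has mean $1$, and $mw_A(e\cdot b)^2$ has mean $Ab\cdot b$. Applying this to the real and imaginary parts of $\widehat{PW}(k)$ and integrating in $k$ proves \eqref{eq:rep}.

By \eqref{eq:symbol} and the decay of $\Phi$, the radii $r\ge r_-$ contribute at most $C\min(1,(r_-|n\times k|)^{-1})|\hat W|^2$. The average of this over $n$ is at most $Cr_-^{-1}(1+|k|)^{-1}|\hat W|^2$, which gives the first bound in \eqref{eq:sob}. If $|k|\le1/r_+$, then $r_+\mu\le\sqrt3$, and the radii $r>r_+$ carry at least a fixed fraction of the full integral in $r$. So $\Df[W]$ controls the frequencies $|k|\le1/r_+$ of $W$, which gives the second bound.
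\end{proof}

The second identity in \eqref{eq:rep} is the reason for using ellipses: the weight $w_A$ needs the directions of the two axes. We now allow $A$ to depend on $x$.

\begin{lemma}\label{lem:var}
Let $A\in H^4$ be a field of symmetric traceless matrices with $|A|\le1$. For every $W\in L^2$,
\begin{equation}\label{eq:var}
\left|\ip{W}{AW}-\int\Big(w_A\Gamma[W]^2+2\Gamma[W]\,\Gamma[AQW]\Big)d\nu\right|\le C_0\Df[W]+Cr_+\|W\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal B(A,W)$ denote the expression inside the absolute value. It is linear in $A$.

Suppose first that $A$ is a constant matrix with $|A|\le1$. By \eqref{eq:rep} and polarization,
\[
\mathcal B(A,W)=\ip{QW}{AQW}+\int\Big(w_A\Gamma[W]^2+2\Gamma[W]\,\Gamma[AQW]\Big)d(\nu_\infty-\nu).
\]
Since $\|\Gamma[AQW]\|_{L^2(\nu_\infty)}\le\|QW\|_2$, formula \eqref{eq:D} gives $|\mathcal B(A,W)|\le5\Df[W]$.

For variable $A$, expand in an orthonormal basis of the five-dimensional space of symmetric traceless matrices. It suffices to treat $A=aA_1$, with $A_1$ constant, $|A_1|=1$, and $|a|\le1$. Let $\chi_\pm=\sqrt{1\pm a/2}$, so that $a=\chi_+^2-\chi_-^2$ and $\chi_+^2+\chi_-^2=2$. For $\chi=\chi_\pm$, write $QW=\nabla\varphi$ with $\|\varphi\|_6\le C\|W\|_2$. Then
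\[
Q(\chi W)-\chi QW=\nabla\Delta^{-1}(\nabla\chi\cdot PW)+P(\varphi\nabla\chi).
\]
The gradient of the right-hand side is bounded in $L^2$ by $C\|W\|_2$, because $\nabla\chi\in L^\infty$ and $\nabla^2\chi\in L^3$. By \eqref{eq:basic}, up to errors of size $Cr_+\|W\|_2$ in $L^2(\nu)$, we may therefore replace
\[
\Gamma[\chi W]\ \text{ by }\ \chi\Gamma[W],\qquad\chi\Gamma[A_1Q(\chi W)]\ \text{ by }\ \Gamma[\chi^2A_1QW].
\]
It follows that, up to errors of size $Cr_+\|W\|_2^2$,
\[
\mathcal B(aA_1,W)=\mathcal B(A_1,\chi_+W)-\mathcal B(A_1,\chi_-W),\qquad\Df[\chi_+W]+\Df[\chi_-W]=2\Df[W].
\]
The constant-coefficient bound now gives \eqref{eq:var}.
\end{proof}

The next lemma is the only place where we use that $J$ comes from a wave function.

\begin{lemma}\label{lem:quant}
The function $d_\kappa\coloneqq\dist(\Gamma[J],\kappa\Z)$ satisfies $\int\kappa d_\kappa\,d\nu\le CL^{-6}$.
\end{lemma}

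\begin{proof}
We claim that for every closed curve $\gamma$ of length at least $\vep$,
\begin{equation}\label{eq:quant}
\dist\Big(\oint_\gamma J\cdot dl,\ \kappa\Z\Big)\le\frac{C_0\vep}{\hbar}\oint_\gamma e_\vep\,|dl| .
\end{equation}
If $|\psi|\ge\frac12$ on $\gamma$, then $\oint_\gamma|\psi|^{-1}J\cdot dl\in\kappa\Z$, and
\[
\big||\psi|^{-1}J-J\big|\le2\hbar|\rho-1||\nabla\psi|\le C_0\vep\hbar^{-1}e_\vep .
\]
Otherwise there are two cases. Either $|\psi|\le\frac34$ on all of $\gamma$, so that $e_\vep\ge\hbar^2/(C_0\vep^2)$ there. Or $|\psi|$ crosses the interval $[\frac12,\frac34]$, and we use $e_\vep\ge\frac{\hbar^2}{2\vep}|\rho-1|\,|\nabla|\psi||$. In both cases $\oint_\gamma e_\vep|dl|\ge\hbar^2/(C_0\vep)$. Since the left-hand side of \eqref{eq:quant} is at most $\pi\hbar$, the claim follows.

Integrating \eqref{eq:quant} over the ellipses gives $\int\kappa d_\kappa\,d\nu\le C\vep\,\E\int_{r_-}^{r_+}r^{-2}dr\le C\vep/r_-$.
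\end{proof}

We now attach a sign to each ellipse. For $z\in\R^3$ with $|z|\le1$, let
\[
s_z(n)\coloneqq|z|^3\sgn(n\cdot z)+\tfrac32(1-|z|^2)\,n\cdot z,\qquad|s_z|\le\tfrac32|z|-\tfrac12|z|^3\le1 .
\]
Given an admissible pair $(v,\xi)$, define
\[
s(x,O)\coloneqq\int\eta_{1/L}(x-y)\,s_{\xi(y)}(n)\,dy .
\]
Then $|s|\le1$, and $s$ vanishes for $x$ outside a fixed ball.

\begin{lemma}\label{lem:lin}
For every field $A\in H^4$ of symmetric traceless matrices,
\begin{align}
\kappa\int s\,\Gamma[J]\,d\nu&=2\la\ip{\curl\xi}{j}+O(\delta_\vep),\label{eq:lin1}\\
\kappa\int w_As\,\Gamma[J]\,d\nu&=\la\ip{\curl\ell(A,\xi)}{j}+O(\delta_\vep).\label{eq:lin2}
\end{align}
\end{lemma}

\begin{proof}
For a unit vector $z$ and a traceless symmetric $A$, direct integration over the sphere gives
\begin{gather*}
\int\sgn(n\cdot z)\,n\,dO=\tfrac12z,\qquad\int(An\cdot n)\sgn(n\cdot z)\,n\,dO=\tfrac14Az-\tfrac18(Az\cdot z)z,\\
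\int(n\cdot z)\,n\,dO=\tfrac13z,\qquad\int(An\cdot n)(n\cdot z)\,n\,dO=\tfrac2{15}Az .
\end{gather*}
The term $Af_1\cdot f_1-Af_2\cdot f_2$ averages to zero for fixed $n$. Hence, for all $|z|\le1$,
\begin{equation}\label{eq:mom}
\int s_z(n)\,n\,dO=\tfrac12z,\qquad\int w_As_z(n)\,n\,dO=\tfrac14\ell(A,z).
\end{equation}

Let $\sigma$ be either $s$ or $w_As$. Then $\|\nabla_x^2\sigma(\cdot,O)\|_2\le CL^2$. By Stokes' theorem and integration by parts,
\begin{align*}
\int\sigma\,\Gamma[J]\,dx&=\int_{rD}\ip{\curl\big(\sigma(\cdot-y_1f_1-y_2f_2,O)\,n\big)}{J}\,dy\\
&=\pi r^2\ip{\curl(\sigma n)}{J}+O(r^3L^2).
\end{align*}
Therefore
\[
\kappa\int\sigma\,\Gamma[J]\,d\nu=2\hbar\log\frac{r_+}{r_-}\,\Big\langle\curl\int\sigma n\,dO,\ J\Big\rangle+O(\hbar r_+L^2).
\]
Here $2\hbar\log(r_+/r_-)=4\la+O(\delta_\vep)$ and $\hbar r_+L^2=O(1/L)$. The map $\ell(A,z)$ is linear in $A$ and polynomial in $z$. So by \eqref{eq:mom}, the field $\int\sigma n\,dO$ differs from $\frac12\xi$, respectively $\frac14\ell(A,\xi)$, by $O(1/L)$ in $H^1$. Finally, \eqref{eq:apriori} lets us replace $J$ by $j$.
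\end{proof}

Define
\begin{equation}\label{eq:q}
q\coloneqq\Gamma[J]^2-\kappa s\,\Gamma[J]+\kappa d_\kappa,\qquad\beta(t)\coloneqq\max(-\kappa,\min(t,\kappa)).
\end{equation}
For $|t|\le\kappa$ we have $\kappa|t|-t^2\le\kappa\dist(t,\kappa\Z)$. For $|t|\ge\kappa$ we have $t^2-\kappa|t|\ge(|t|-\kappa)^2$. Since $|s|\le1$, this gives the pointwise inequality
\begin{equation}\label{eq:qpos}
q\ge\big(\Gamma[J]-\beta(\Gamma[J])\big)^2\ge0 .
\end{equation}
We can now write the modulated energy as a sum of nonnegative terms, up to a small error.

\begin{prop}\label{prop:coer}
For every admissible pair $(v,\xi)$,
\begin{equation}\label{eq:coer}
2\G(\psi;v,\xi)=\Uf+\Df[J-v]+\int q\,d\nu+O(\delta_\vep).
\end{equation}
In particular, $\G(\psi;v,\xi)\ge-C\delta_\vep$, and $\|j-v\|_{H^{-2}}^2\le C\big(|\G(\psi;v,\xi)|+\delta_\vep\big)$.
\end{prop}

\begin{proof}
By \eqref{eq:apriori},
\[
2\G=\Uf+\|J-v\|_2^2-2\la\ip{\curl\xi}{j}+O(\vep L).
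\]
By \eqref{eq:basic}, $\|\Gamma[v]\|_\nu\le Cr_+$, so $\|J-v\|_2^2=\Df[J-v]+\|\Gamma[J]\|_\nu^2+O(r_+)$. By Lemma \ref{lem:quant} and \eqref{eq:lin1},
\[
\|\Gamma[J]\|_\nu^2=\int q\,d\nu+2\la\ip{\curl\xi}{j}+O(\delta_\vep).
\]
This proves \eqref{eq:coer}. The last assertion follows from \eqref{eq:sob}, \eqref{eq:apriori}, and the embedding $L^1\subset H^{-2}$.
\end{proof}

\subsection{The corrector}\label{ssec:cor}
It remains to treat the cross term in \eqref{eq:var}. For this we use the equation.

\begin{prop}\label{prop:cor}
Let $A\in C^1([0,T];H^4)$ be matrix-valued. There is a Lipschitz function $\K:[0,T]\to\R$ such that $|\K|\le C\vep L$ and, for almost every $t$,
\begin{equation}\label{eq:cor}
\frac{d\K}{dt}=\int\beta(\Gamma[J])\,\Gamma[AQJ]\,d\nu+O(1/L).
\end{equation}
\end{prop}

\begin{proof}
Let $\Xi\coloneqq\nabla(-\Delta)^{-1}\eta_{r_0}*(\rho-1)$. By \eqref{eq:cons} and \eqref{eq:apriori},
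\[
\p_t\Xi=Q\eta_{r_0}*j,\qquad\|\nabla\Xi\|_2+\|\Xi\|_6\le C\vep L .
\]
Put $\mathfrak m\coloneqq\vep L^2$, and define
\[
b\coloneqq\beta(\Gamma[\eta_{r_0}*j]),\qquad M\coloneqq\Gamma[A\Xi],\qquad\widetilde M\coloneqq\max(-\mathfrak mr,\min(M,\mathfrak mr)),
\]
\[
\K\coloneqq\int b\,\widetilde M\,d\nu .
\]
For fixed $\vep$, the functions $b$ and $\widetilde M$ are Lipschitz in time with values in $L^2(\nu)$. So $\K$ is Lipschitz, and almost everywhere
\begin{equation}\label{eq:dK}
\frac{d\K}{dt}=\int\p_tb\,\widetilde M\,d\nu+\int_{\{|M|\le\mathfrak mr\}}b\,(\Lambda+\Lambda_1+\Lambda_2)\,d\nu,
\end{equation}
where
\[
\Lambda\coloneqq\Gamma[AQ\eta_{r_0}*J],\qquad\Lambda_1\coloneqq\Gamma[AQ\eta_{r_0}*(j-J)],\qquad\Lambda_2\coloneqq\Gamma[(\p_tA)\Xi].
\]

\emph{Step 1: removing the mollifiers.} For $F\in L^2$ we have $\|F-\eta_{r_0}*F\|_{H^{-1/2}}\le Cr_0^{1/2}\|F\|_2$. Multiplication by $A$ is bounded on $H^{-1/2}$. By \eqref{eq:sob},
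\[
\|\Gamma[J-\eta_{r_0}*J]\|_\nu+\|\Lambda-\Gamma[AQJ]\|_\nu\le C(r_0/r_-)^{1/2}=C/L .
\]
The function $\beta$ is $1$-Lipschitz and bounded by $\kappa$. So by \eqref{eq:basic} and \eqref{eq:apriori},
\[
\|b-\beta(\Gamma[\eta_{r_0}*J])\|_\nu^2\le2\kappa\|\Gamma[\eta_{r_0}*(j-J)]\|_{L^1(\nu)}\le C\kappa\,\vep L/r_-\le CL^{-6}.
\]
By \eqref{eq:rep}, $\|\Gamma[J]\|_\nu+\|\Gamma[AQJ]\|_\nu\le C$. It follows that $\|b\|_\nu+\|\Lambda\|_\nu\le C$ and
\begin{equation}\label{eq:bL}
\int b\,\Lambda\,d\nu=\int\beta(\Gamma[J])\,\Gamma[AQJ]\,d\nu+O(1/L).
\end{equation}

\emph{Step 2: the truncation of $M$.} Since $A\in L^\infty$ and $\nabla A\in L^3$, we have $\|\curl(A\Xi)\|_2\le C\vep L$. By \eqref{eq:fixed}, $\|M\|_{L^2_x}\le Cr^2\vep L$. Thus $|\K|\le\|b\|_\nu\|M\|_\nu\le C\vep L$. Chebyshev's inequality gives
\[
\nu(\{|M|>\mathfrak mr\})\le C\int_{r_-}^{r_+}\frac{r^4\vep^2L^2}{\mathfrak m^2r^2}\frac{dr}{r^3}\le\frac CL .
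\]
Hence
\[
\int_{\{|M|>\mathfrak mr\}}|b\,\Lambda|\,d\nu\le\kappa\|\Lambda\|_\nu\,\nu(\{|M|>\mathfrak mr\})^{1/2}\le CL^{-3/2}.
\]

\emph{Step 3: the terms $\Lambda_1$ and $\Lambda_2$.} As in Step 2, $\|\Lambda_2\|_\nu\le C\vep L$, so $\int|b\Lambda_2|\,d\nu\le C\vep L$. The kernel of $F\mapsto Q\eta_{r_0}*F$ is bounded by $C(r_0+|x|)^{-3}$. Its restriction to the unit ball has $L^1$ norm at most $CL$, and the rest has $L^2$ norm at most $C$. Therefore
\[
\|AQ\eta_{r_0}*(j-J)\|_1\le C(L\|A\|_\infty+\|A\|_2)\|j-J\|_1\le C\vep L^2 .
\]
By \eqref{eq:basic}, $\int|b\Lambda_1|\,d\nu\le C\kappa\,\vep L^2/r_-\le CL^{-5}$.

\emph{Step 4: circulations change slowly.} Gradients have zero circulation, so \eqref{eq:cons} gives $|\p_tb|\le|\Gamma[\eta_{r_0}*\dv\Tf]|$. By \eqref{eq:fixed} and \eqref{eq:apriori}, $\|\p_tb\|_{L^1_x}\le Cr/r_0$. Consequently,
\[
\int|\p_tb\,\widetilde M|\,d\nu\le C\int_{r_-}^{r_+}\frac r{r_0}\,\mathfrak mr\,\frac{dr}{r^3}\le\frac{C\mathfrak mL}{r_0}=\frac CL .
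\]
Inserting Steps 2--4 and \eqref{eq:bL} into \eqref{eq:dK} proves \eqref{eq:cor}.
\end{proof}

We arrive at the commutator estimate, which is the central inequality of the article.

\begin{prop}\label{prop:comm}
Let $A\in C^1([0,T];H^4)$ be symmetric and traceless, with $|A|\le1$, and let $\K$ be given by Proposition \ref{prop:cor}. Let $(v^t,\xi^t)$ be admissible pairs, bounded in $H^4$, with $\supp\xi^t$ in a fixed ball. Then for almost every $t\in[0,T]$,
\begin{equation}\label{eq:comm}
\Big|\Sf(\psi;A,v,\xi)-2\frac{d\K}{dt}\Big|\le C_0\,\G(\psi;v,\xi)+C\delta_\vep .
\end{equation}
\end{prop}

\begin{proof}
Let $W=J-v$. By \eqref{eq:TJ} and \eqref{eq:apriori},
\[
\big|\Sf-\ip{W}{AW}+\la\ip{\curl\ell(A,\xi)}{j}\big|\le\Uf+C\vep L .
\]
We have $QW=QJ$ and $\|\Gamma[W]-\Gamma[J]\|_\nu\le Cr_+$. So Lemma \ref{lem:var} gives
\[
\Big|\ip{W}{AW}-\int w_A\Gamma[J]^2d\nu-2\int\Gamma[J]\,\Gamma[AQJ]\,d\nu\Big|\le C_0\Df[W]+Cr_+ .
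\]
For the first integral, write $\Gamma[J]^2=q+\kappa s\Gamma[J]-\kappa d_\kappa$. Using $q\ge0$, $|w_A|\le4$, Lemma \ref{lem:quant}, and \eqref{eq:lin2}, we get
\[
\Big|\int w_A\Gamma[J]^2d\nu-\la\ip{\curl\ell(A,\xi)}{j}\Big|\le4\int q\,d\nu+C\delta_\vep .
\]
For the second integral, note that $\|\Gamma[AQJ]\|_\nu^2\le\|QW\|_2^2\le\Df[W]$. By \eqref{eq:qpos} and \eqref{eq:cor},
\[
\Big|\int\Gamma[J]\,\Gamma[AQJ]\,d\nu-\frac{d\K}{dt}\Big|\le\Big(\int q\,d\nu\Big)^{1/2}\Df[W]^{1/2}+\frac CL .
\]
Altogether, the left-hand side of \eqref{eq:comm} is at most $C_0(\Uf+\Df[W]+\int q\,d\nu)+C\delta_\vep$. Now apply \eqref{eq:coer}.
\end{proof}

\subsection{Gronwall argument}\label{ssec:gron}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:coer}, we can fix $C$ so that
\[
\G_+(t)\coloneqq\G(\psi^t;v^t,\xi^t)+C\delta_\vep\ge\delta_\vep\qquad\text{on }[0,T].
\]
We estimate the three terms on the right-hand side of \eqref{eq:td}.

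The defect $\Sf$ is linear in $A$. Applying Proposition \ref{prop:comm} to a constant multiple of $A$, we obtain a Lipschitz function $\K_1=O(\vep L)$ with $|\Sf-\frac{d}{dt}\K_1|\le C\G_+$.

The field $Z$ is smooth and compactly supported. By \eqref{eq:cal}, it satisfies $|Z|^2+|Z\cdot\xi|\le C(1-|\xi|^2)$. So there is $\theta>0$ such that $|\xi\pm\theta Z|\le1$ on $[0,T]\times\R^3$. Proposition \ref{prop:coer} applies to the admissible pairs $(v,\xi\pm\theta Z)$ and gives
\[
\G(\psi;v,\xi)\mp\theta\la\ip{\curl Z}{j}=\G(\psi;v,\xi\pm\theta Z)\ge-C\delta_\vep .
\]
Hence $|\ip{\curl Z}{j}|\le C\G_+$.

By \eqref{eq:apriori}, both $\ip{\Bf}{\rho-1}$ and $\ip{\p_t\Bf}{\rho-1}$ are $O(\vep L)$. Integrating \eqref{eq:td}, we find
\[
\G_+(t)\le\G_+(0)+C\vep L+C\int_0^t\G_+(\tau)\,d\tau .
\]
Gronwall's lemma and Proposition \ref{prop:coer} give \eqref{eq:main}.

Now assume \eqref{eq:wp}. By \eqref{eq:apriori}, $J_\vep^0\rightharpoonup v^0$ in $L^2$ and $\ip{X^0}{j_\vep^0}\to\ip{X^0}{v^0}$. Since $\ip{\curl\xi^0}{v^0}=|\om^0|(\R^3)$, we get $\G(\psi_\vep^0;v^0,\xi^0)\to0$. The convergence follows from \eqref{eq:main}.
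\end{proof}

\subsection{Proof of Theorem \ref{thm:diss}}\label{ssec:diss}
For divergence-free $\phi\in C_c^\infty$, equation \eqref{eq:cons} gives
\begin{equation}\label{eq:weak}
\frac d{dt}\ip{\phi}{j_\vep}=\int\nabla\phi:\Tf_\vep\,dx,
\end{equation}
and the right-hand side is bounded by $2\E(\psi_\vep)\|\nabla\phi\|_\infty$. By \eqref{eq:apriori} and the Arzel\`a--Ascoli theorem, along a subsequence $PJ_\vep^t\rightharpoonup v^t$ in $L^2$ for every $t$. The limit is weakly continuous, and $t\mapsto\ip{\phi}{v^t}$ is Lipschitz. In particular, $\curl j_\vep^t\to\om^t$ for every $t$. Any weak-$*$ limit of $J_\vep$ in $L^\infty(\R;L^2)$ is divergence-free, by \eqref{eq:cons} and \eqref{eq:apriori}, and hence equals $v$. So $j_\vep\to v$ in distributions on $\R\times\R^3$.

Let $(\bar v,\xi)$ be a time-independent admissible pair. For every $t$, $\G(\psi_\vep^t;\bar v,\xi)$ converges to
\[
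\mathcal G^t(\bar v,\xi)\coloneqq\E_0-\ip{\bar v}{v^t}+\tfrac12\|\bar v\|_2^2-\la\ip{\curl\xi}{v^t},
\]
which is nonnegative by Proposition \ref{prop:coer}. Optimizing over $(\bar v,\xi)$ shows that $\om^t$ is a finite measure and that $\Hc(v^t)\le\E_0$.

To prove \eqref{eq:diss}, we may assume $\|\nabla\phi\|_\infty=1$. Let $A$ be the symmetric part of $\nabla\phi$. Insert \eqref{eq:weak} into \eqref{eq:comm}, integrate over a time interval, and let $\vep\to0$. The corrector $\K$ disappears in the limit. By Lebesgue's differentiation theorem, for almost every $t$,
\begin{equation}\label{eq:lim}
\Big|\frac d{dt}\ip{\phi}{v^t}-2\ip{A\bar v}{v^t}+\ip{A\bar v}{\bar v}-\la\int\ell(A,\xi)\cdot d\om^t\Big|\le C_0\,\mathcal G^t(\bar v,\xi).
\end{equation}
Both sides are continuous in $(\bar v,\xi)$ for the $L^2\times L^\infty$ norm, and the set of admissible pairs is separable for this norm. So we can choose one null set of times for all pairs.

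Fix $t$ outside this set. Choose admissible pairs with $\bar v\to v^t$ in $L^2$ and $\xi\to\hat\om^t$ in $L^1(|\om^t|)$. Then $\mathcal G^t(\bar v,\xi)\to\E_0-\Hc(v^t)$. Since $\ell(A,z)\cdot z=-Az\cdot z$ for $|z|=1$, inequality \eqref{eq:lim} becomes \eqref{eq:diss}. \qed

\subsection{Proofs of Propositions \ref{prop:data} and \ref{prop:bundle}}\label{ssec:ex}

\begin{proof}[Proof of Proposition \ref{prop:data}]
This is a version on $\R^3$ of the upper bound in \cite{BJOS}. We give a short probabilistic proof. Note that $\supp\om^0\subset\supp\xi^0$ is compact. Fix $\sigma\in(0,1)$.

\emph{Step 1: approximation by a link.} We claim that there are $h,c>0$ and a smooth oriented link $\Sigma$ such that
\begin{equation}\label{eq:link}
c|\Sigma|\le\|\om^0\|_1+\sigma,\qquad\|v'-v^0\|_2\le\sigma,
\end{equation}
where $v'\in L^2$ is the divergence-free field with vorticity $c\,\eta_h*[\Sigma]$.

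Choose $h$ with $\|\eta_h*v^0-v^0\|_2\le\sigma/2$. Let $\mathbb B$ be a ball containing $\supp\om^0$, and let $\gamma_x$ be the integral curve of $\om^0$ from $x$ on the time interval $[0,S]$. The flow preserves $\mathbb B$ and Lebesgue measure. Hence, as in \cite{Smi},
\[
\om^0=\frac1S\int_{\mathbb B}[\gamma_x]\,dx,\qquad\|\om^0\|_1=\frac1S\int_{\mathbb B}|\gamma_x|\,dx .
\]
Close each curve by a segment, which changes both expressions by $O(1/S)$ in total mass. Replace the integrals by Riemann sums with equal weights. Then round the corners and perturb the curves so that they are embedded and disjoint. This produces measures $c[\Sigma]$, supported in a fixed ball, which converge weakly to $\om^0$ with $\limsup c|\Sigma|\le\|\om^0\|_1$. After convolution with $\eta_h$, they converge in $L^{6/5}$. So the corresponding velocity fields converge in $L^2$ to $\eta_h*v^0$, which proves the claim.

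\emph{Step 2: one copy of the link.} Using a Seifert surface of $\Sigma$ and its framing, choose a smooth $F:\R^3\to\mathbb C$ with zero set $\Sigma$, equal to $1$ outside a compact set, such that $dF$ is an orientation-preserving isometry on each normal plane of $\Sigma$. Let $U\coloneqq F/\max(|F|,\vep)$. In tubular coordinates one finds
\[
\|\nabla U\|_2^2=2\pi L|\Sigma|+O(1),\qquad|\{|U|<1\}|=O(\vep^2).
\]
Moreover, $\operatorname{Im}(\bar U\nabla U)$ converges in $L^1$ to the compactly supported field $a\coloneqq\operatorname{Im}(\nabla F/F)$, and $\curl a=2\pi[\Sigma]$. Thus $v'=\frac c{2\pi}\eta_h*a+\nabla\varphi$ for some $\varphi\in H^\infty$.

\emph{Step 3: random translates.} Let $N=\lfloor c/\kappa\rfloor$, and let $y_1,\dots,y_N$ be independent points with density $\eta_h$. Set
\[
\psi\coloneqq e^{i\varphi/\hbar}\prod_{i=1}^NU(\cdot-y_i)\in1+H^1 .
\]
Put $g\coloneqq\eta_h*|U|^2$ and $a_\vep\coloneqq\eta_h*\operatorname{Im}(\bar U\nabla U)$. Then $g=1+O(\vep^2)$ in $C^1$ and $a_\vep\to\eta_h*a$ uniformly, while $g-1$ and $a_\vep$ are supported in a fixed ball. Independence gives
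\begin{align*}
\mathbb E\,j&=g^N\nabla\varphi+N\hbar g^{N-1}a_\vep,\\
\mathbb E\,\hbar^2|\nabla\psi|^2&=g^N|\nabla\varphi|^2+2N\hbar g^{N-1}\nabla\varphi\cdot a_\vep+N(N-1)\hbar^2g^{N-2}\big(|a_\vep|^2+\tfrac14|\nabla g|^2\big)\\
&\quad+N\hbar^2g^{N-1}\eta_h*|\nabla U|^2 .
\end{align*}
The potential energy is $O(N\hbar^2)=o(1)$, since $|\psi|\le1$, with equality outside a set of measure $O(N\vep^2)$. As $N\hbar\to c/2\pi$ and $\hbar L=2\la$, we obtain $\mathbb E\,j\to v'$ in $L^2$ and $\mathbb E\,\E(\psi)\to\frac12\|v'\|_2^2+\la c|\Sigma|$. By \eqref{eq:link},
\[
\lim_{\vep\to0}\mathbb E\,\G(\psi;v^0,\xi^0)=\tfrac12\|v'-v^0\|_2^2+\la c|\Sigma|-\la\ip{\curl\xi^0}{v'}\le C\sigma,
\]
with $C$ independent of $\sigma$.

Choose a realization for which $\G$ is at most its expectation. Since $\G$ is continuous on $1+H^1$, we may approximate this realization by an element of $1+H^\infty$. A diagonal argument in $\sigma$ gives $\psi_\vep^0$ with $\limsup\G(\psi_\vep^0;v^0,\xi^0)\le0$. By \eqref{eq:G} and \eqref{eq:apriori}, $\E\le C+C\E^{1/2}+C\vep L\,\E$, so the energies are bounded. Proposition \ref{prop:coer} then shows that $\G\to0$ and $j_\vep^0\to v^0$ in $H^{-2}$. By \eqref{eq:G}, $\E(\psi_\vep^0)\to\Hc(v^0)$.
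\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bundle}]
On the tube $\gamma^t(\mathcal O\times\mathbb S^1)$, let $\tau$ be the unit tangent field of the lines, and regard the label $a$ as a function of $(t,x)$. Set $X_0\coloneqq v+\la\curl\tau$. Since
\[
\curl\tau=\tau\times(\tau\cdot\nabla)\tau+(\tau\cdot\curl\tau)\tau,
\]
the field $X_0$ differs from the velocity of the lines by a multiple of $\tau$. Hence its flow carries each line to the line with the same label. With $\Pi\coloneqq I-\tau\otimes\tau$, this gives
\[
\p_t\om=\curl(X_0\times\om),\qquad(\p_t+X_0\cdot\nabla)a=0,\qquad(\p_t+X_0\cdot\nabla)\tau=\Pi(\tau\cdot\nabla)X_0 .
\]

Choose $\chi\in C_c^\infty(\mathcal O)$ with $0\le\chi\le1$ and $\chi=1$ near $\supp\varpi$. Define $\xi\coloneqq\chi(a)\tau$, extended by zero. Then $\xi\cdot\om=|\om|$, and on the tube
\[
X=X_0+Y,\qquad Y=\la(\chi-1)\curl\tau+\la\nabla\chi\times\tau .
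\]
Since $Y=0$ on $\supp\om$, the first condition in \eqref{eq:cal} holds.

The function $1-\chi$ is nonnegative on $\R^2$ and has bounded second derivatives, so $|\nabla\chi|^2\le C(1-\chi)$. Since $\tau\cdot\nabla a=0$, it follows that
\[
|Y|+|\tau\cdot\nabla Y|\le C\sqrt{1-\chi}
\]
on the support of $\xi$. Substituting into the definition of $\Rf$, we find
\[
\Rf=\Big(Y\cdot\nabla\chi+(\chi^3-\chi)A\tau\cdot\tau\Big)\tau+\chi\Big(Y\cdot\nabla\tau-\Pi(\tau\cdot\nabla)Y\Big).
\]
The first term is $O(1-\chi)$. The second is orthogonal to $\tau$ and is $O(\sqrt{1-\chi})$. As $1-\chi\le1-|\xi|^2$, and $\Rf=0$ off the support of $\xi$, the second condition in \eqref{eq:cal} follows.
\end{proof}

\end{document}
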